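\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\medskip}
\newenvironment{rmk}{\medskip\noindent{\bf Remark}\ }{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HP}{\mathbb HP}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Rm}{\operatorname{Rm}}
\begin{document}
\sloppy
\title{Surgery and Ricci flow out of cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a Riemannian cone of positive scalar curvature over a sphere can be smoothed by the Ricci flow. In dimension $4$ this is always possible, by an expanding soliton on $\R^4$. We prove that the flow cannot remove certain necks obtained by a surgery of codimension $3$ or more. As a result we find such cones which are asymptotic to no expanding soliton on $\R^m$ for $m\geq 6$, and from which no Ricci flow on any manifold emerges for $m\geq 9$. Their links are isotopic to the round metric through metrics of positive scalar curvature.
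\end{abstract}

\section{Introduction}
The Ricci flow $\partial_tg_t=-2\operatorname{Ric}(g_t)$ can be started from any smooth metric on a closed manifold. To continue it past a singular time one would like to start it from singular spaces as well, and the basic case is the \emph{cone}
$$C(h)=((0,\infty)\times M,\ dr^2+r^2h)$$
over a closed Riemannian manifold $(M,h)$, its \emph{link}.

In this paper all Ricci flows are smooth, connected and complete, with bounded curvature on compact time intervals. We say that a Ricci flow $(X,g_t)$, $0<t\leq T_0$, \emph{comes out of} $C(h)$ if there is an open embedding $\phi:(0,r_0)\times M\to X$ such that $\phi^*g_t\to dr^2+r^2h$ locally smoothly as $t\to0$. Nothing is assumed about the topology of $X$ or about the rest of the metric. The main examples are the self-similar flows of the \emph{expanding solitons} asymptotic to $C(h)$. Others are the closed flows starting from a space with a conical point.

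Such flows are known to exist for round links (Bryant, see \cite{chod}), for cones close to Euclidean space (Koch and Lamm \cite{KL}), and under positivity assumptions on the curvature operator (Schulze and Simon \cite{SS}, Deruelle \cite{der}, Gianniotis and Schulze \cite{GS}). Conlon, Deruelle and Sun \cite{CDS} decided when a K\"ahler cone has a K\"ahler expanding soliton. In dimension $4$ the sign of the scalar curvature is enough.

\begin{thm}[Bamler and Chen \cite{BC}]\label{bc}
Every cone over $S^3$ with nonnegative scalar curvature is the asymptotic cone of a gradient expanding soliton on $\R^4$.
\end{thm}

The problem we consider is whether this remains true in higher dimensions, either on $\R^m$ or at least on some manifold. The link of an asymptotically conical soliton has to be a boundary, but this says nothing about spheres. Index theory gives obstructions in two related problems: Poincar\'e--Einstein fillings (Gursky, Han and Stolz \cite{GH,GHS}) and smoothings of positive scalar curvature (Cecchini, Frenck and Zeidler \cite{CFZ}). These concern a fixed spin manifold, and links on the sphere which are not isotopic to the round metric. Here \emph{isotopic} always means joined by a path of metrics of positive scalar curvature. For links isotopic to the round metric we know of no earlier obstruction, even on $\R^m$. We will prove the following.

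\begin{thm}\label{cone}
For every $m\geq 6$ there is a metric $h$ on $S^{m-1}$, isotopic to the round metric, such that $C(h)$ has positive scalar curvature and the following holds.
\begin{description}
\item{(i)} Suppose that a Ricci flow comes out of $C(h)$, and that $\phi(\{r\}\times S^{m-1})$ bounds a compact domain $X_-$ on the side of smaller $r$. Then $H^3(X_-;\Z_2)\neq0$. In particular no expanding soliton on $\R^m$ is asymptotic to $C(h)$, and no Ricci flow on $S^m$ comes out of it.
\item{(ii)} If $m\geq9$, then $h$ can be chosen so that no Ricci flow on any manifold comes out of $C(h)$. In particular no smooth expanding soliton is asymptotic to $C(h)$.
\end{description}
\end{thm}
We do not settle the case $m=5$ of (i) or the cases $5\leq m\leq 8$ of (ii), and we say nothing about solitons with singularities.

Our method comes from the surgery theory of the Yamabe invariant. In general a surgery along a submanifold $W$ of positive dimension is only known to preserve this invariant up to a threshold \cite{ADH}, since test functions can concentrate in the gluing region. With symmetry there is no loss.

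\begin{thm}[Sung \cite{sung}]
Let $M$ be obtained from a closed $G$-manifold $M_0$ by an equivariant surgery along a submanifold $W$ of codimension at least $3$ on which $G$ acts locally transitively. Then the equivariant Yamabe invariants satisfy $Y_G(M)\geq Y_G(M_0)$.
\end{thm}
The reason is that symmetry makes the problem subcritical on the neck, so that a function of bounded energy has almost no mass on a thin neck. Such a function is then moved to $M_0$ by a cut-off whose gradient is paid for by the scalar curvature gained in the Gromov--Lawson bending \cite{GL}. (Large scalar curvature was used in a similar way for eigenspinors by B\"ar and Dahl \cite{BD}.) We apply this idea to the conjugate heat kernels of a Ricci flow. No symmetry is needed, because the elapsed time fixes the scale. It turns out that after a short time the flow sees $M_0$ instead of $M$, unless it has become singular.

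For a closed submanifold $W\subset M_0$, let $M_0\sharp_WM_0$ be the double of the complement of an open tubular neighborhood of $W$, i.e.\ two copies of $M_0$ glued along $W$. Let $B^d(L)\subset\R^d$ be the ball of radius $L$. Our main theorem is the following.

\begin{thm}\label{main}
Let $M_0$ be a closed connected $k$-manifold of positive scalar curvature which is not the boundary of a compact manifold. Let $W\subset M_0$ be a nonempty closed submanifold of codimension $q\geq3$, and let $d\geq1$. Then there are a metric $h$ of positive scalar curvature on $M=M_0\sharp_WM_0$ and constants $\epsilon,L,T_*>0$ with the following property. If $(X,g_t)$, $0\leq t\leq T$, is a Ricci flow of dimension $k+d$, and an open subset of $(X,g_0)$ is $\epsilon$-close in $C^4$ to $(M,h)\times B^d(L)$, then $T<T_*$.
\end{thm}
Thus one neck forces a singularity, whatever the rest of $X$ is, although its cross-section $M$ is a boundary. A round cross-section does not have this property, as Bryant's solitons with small cone angle show. In the final section we apply the theorem to $S^8=\HP^2\sharp_{\HP^1}\HP^2$ and prove Theorem \ref{cone}.

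\section{Approximation of metric for Ricci flow}
We first recall the standard facts on the heat kernel. Let $(X,g_t)$, $0\leq t\leq T$, be a Ricci flow of dimension $m$. We write $s$ for the scalar curvature and $\Delta=\operatorname{div}\operatorname{grad}$. By the maximum principle $s\geq -m/2t$.

For $0\leq t'\leq t$ let $\nu_{x,t;t'}$ be the probability measure on $X$ such that $u(x,t)=\int u(\cdot,t')\,d\nu_{x,t;t'}$ for every bounded solution of $\partial_tu=\Delta u$. When $(x,t)$ is understood and $t>0$, we write
$$\nu=\nu_{x,t;0}=(4\pi t)^{-m/2}e^{-f}\,dV_{g_0}.$$
For a bounded Lipschitz function $u_0$, the \emph{heat extension} of $u_0$ is the bounded solution $u$ with initial value $u_0$. Since $(\partial_t-\Delta)|du|^2=-2|\nabla du|^2$, we have $|du|\leq\sup|du_0|$. Since $(\partial_t-\Delta)u^2=-2|du|^2$,
\begin{equation}\label{var}
\Var_\nu(u_0):=\int|u_0-u(x,t)|^2d\nu=2\int_0^t\!\!\int|du|^2\,d\nu_{x,t;t'}\,dt'.
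\end{equation}

\begin{thm}[Perelman \cite{perel}, Hein and Naber \cite{HN}, Bamler \cite{bam}]\label{heat}
With gradients and scalar curvature taken at time $0$ in (i) and (ii), the following hold.
\begin{description}
\item{(i)} $\Var_\nu(u_0)\leq 2t\int|du_0|^2d\nu$. This applies to bounded Lipschitz functions and to $u_0=f$.
\item{(ii)} $t\int(|df|^2+s)\,d\nu\leq m/2$.
\item{(iii)} There is $c=c(m)>0$ such that, if $\int f\,d\nu\geq m/2-c$, then $|\Rm|\leq 1/(c^2t)$ on $B_{g_t}(x,c\sqrt t)\times[(1-c^2)t,t]$.
\end{description}
\end{thm}
Part (i) is the Poincar\'e inequality of \cite{HN}. Parts (ii) and (iii) are Proposition 5.13 and Theorem 10.2 of \cite{bam}. For noncompact flows of bounded curvature see the appendix of \cite{bam2}.

To obtain a lower bound for $s$ on all of $X$ we will wait for a short time. During this time the neck changes little, by the following lemma.

\begin{lem}\label{pseudo}
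\begin{description}
\item{(i)} There is $c=c(m)>0$ such that, if at time $0$ we have $|\Rm|\leq\rho^{-2}$ on $B(x,\rho)$ and $\operatorname{inj}(x)\geq\rho$, then $|\Rm|\leq(c\rho)^{-2}$ on $B_{g_0}(x,c\rho)$ for $t\leq\min(T,(c\rho)^2)$.
\item{(ii)} Given $\Lambda,\kappa>0$ there is $t_0\in(0,1)$ with the following property. If at time $0$ we have $|\Rm|+|\nabla\Rm|+|\nabla^2\Rm|\leq\Lambda$ on $B(x,1)$ and $\operatorname{inj}(x)\geq1/\Lambda$, then $|g_t-g_0|_{g_0}+|s_{g_t}-s_{g_0}|\leq\kappa$ at $x$ for $t\leq\min(T,t_0)$.
\end{description}
\end{lem}
\begin{proof}
Part (i) is Perelman's pseudolocality theorem \cite[Theorem 10.3]{perel}; see \cite{CTY} for the noncompact case. In (ii), part (i) and Shi's local estimates with initial derivative bounds \cite[Theorem 3.29]{MT} bound $\Rm$ and its first two derivatives at $x$ for a definite time. Hence they bound $\partial_tg$ and $\partial_ts$.
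\end{proof}

Next we construct metrics on $M=M_0\sharp_WM_0$ which approximate two copies of $M_0$. Fix a metric $h_0$ on $M_0$ with $s_{h_0}\geq2$. Let $r$ be the distance from $W$, and write $h_0=dr^2+h_r$ for $0<r\leq r_0$. Let $s_r$ be the scalar curvature of $h_r$, and let $H=\frac12\operatorname{tr}\partial_rh_r$.

Take $0<\varepsilon<r_0/2$ and a smooth function $y$ on $[\varepsilon,r_0]$ with $y(\varepsilon)=1$, $y'(\varepsilon)<0$, $0\leq y<1$ for $r>\varepsilon$, and $y=0$ near $r_0$. On $M_0-\{r<\varepsilon\}$ replace $h_0$ by
$$h_y=\frac{dr^2}{1-y(r)}+h_r .$$
In the coordinate $v$ given by $r=\varepsilon+v^2$, this doubles to a smooth metric on $M$. The folding map $\pi:M\to M_0$ is smooth and satisfies $\pi^*h_0\leq h_y$.

Let a dot denote the derivative in radial arc length, so that $\dot r^2=1-y$ and $\ddot r=-y'/2$. If $A$ is the second fundamental form of the level sets of $r$ in $h_0$, then
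$$s_{h_y}=s_r-2H\ddot r-\dot r^2(2\partial_rH+|A|^2+H^2).$$
Comparing with the case $y=0$ gives
\begin{equation}\label{scal}
s_{h_y}=(1-y)\,s_{h_0}+y\,s_r+Hy'.
\end{equation}
This is the Gromov--Lawson bending with angle $\arcsin\sqrt y$. As in \cite{sung}, we keep the angle small over a long range of $\log r$, in order to make room for a cut-off.

\begin{prop}\label{neck}
For all large $j$ there are a metric $h_j=h_{y_j}$ on $M$ and a smooth function $\eta:M\to[0,1]$, depending on $j$, with the following properties.
\begin{description}
\item{(i)} $s_{h_j}\geq1$.
\item{(ii)} $\eta=0$ near $\{r=\varepsilon\}$ and $\eta=1$ where $r\geq j^{-2}$. On the support of $\eta$ we have $(1-1/j)h_j\leq\pi^*h_0\leq h_j$.
\item{(iii)} $|d\eta|^2+\mathbf 1_{\{\eta<1\}}\leq (C/j)\,s_{h_j}$, where $C$ is independent of $j$.
\end{description}
\end{prop}
\begin{proof}
We have $s_r=(q-1)(q-2)r^{-2}+O(r^{-1})$ and $H=(q-1)r^{-1}+O(1)$. Since $q\geq3$, we may take $r_0\leq1/2$ so small that $s_r\geq\frac32r^{-2}$ and $0<H\leq q/r$ for $r\leq r_0$. Fix a cut-off $\chi(r)$ which is $1$ on $[0,r_0/2]$ and $0$ near $r_0$, and set
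$$y_j=\chi(r)\,(\varepsilon/r)^{1/j}.$$
For $j\geq2q$ and $r\leq r_0/2$, formula (\ref{scal}) gives
\begin{equation}\label{gain}
s_{h_j}\geq2(1-y_j)+\Big(\frac32-\frac qj\Big)\frac{y_j}{r^2}\geq 2+\frac{y_j}{2r^2}.
\end{equation}
For fixed $j$, both $y_j$ and $y_j'$ tend to $0$ uniformly on $[j^{-2},r_0]$ as $\varepsilon\to0$. So we can choose $\varepsilon=\varepsilon_j$ such that (i) holds and $y_j\leq1/2j$ for $r\geq j^{-2}$.

Let $\eta=\eta_*(jy_j)$, where $\eta_*$ is a fixed cut-off equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Then (ii) is clear. Where $\eta<1$ we have $y_j\geq1/2j$ and $r\leq j^{-2}$, so (\ref{gain}) gives $s_{h_j}\geq1/(4jr^2)\geq j$. Where $d\eta\neq0$ we also have $y_j\leq1/j$, and hence $|d\eta|\leq Cj|y_j'|=Cy_j/r\leq C/(jr)$. This proves (iii).
\end{proof}

\section{Proof of Main theorem}
Put $m=k+d$ and $T=4m$. We show that Theorem \ref{main} holds with $T_*=T+1$ and $h=h_j$, for every sufficiently large $j$. Suppose that for infinitely many $j$ no choice of $\epsilon$ and $L$ works. Below, $C$ denotes constants independent of $j$, and $o(1)$ denotes quantities which tend to $0$ uniformly as $j\to\infty$.

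Apply Lemma \ref{pseudo}(ii) to a flow violating the theorem. If $\epsilon$ is small, it gives a time $t_j\in(0,1)$, independent of $L$, during which the neck hardly changes. Restart the flow at $t_j$ and shorten the neck slightly. Since $L$ is at our disposal, we get for each $j$ a Ricci flow $(X,g_t)$, $0\leq t\leq T$, and an open set $N=M\times B^d(L)\subset X$ with $L\geq j/t_j$, such that at time $0$
\begin{equation}\label{start}
|g_0-(h_j+dz^2)|\leq\frac1j\ \text{ and }\ s\geq\frac{s_{h_j}}2\ \text{ on }N,\qquad s\geq-\frac m{2t_j}\ \text{ on }X .
\end{equation}
Here $z$ is the coordinate on $B^d(L)$, and the norm is that of $h_j+dz^2$.

Fix an isometric embedding $M_0\subset\R^{a}$ and put $S=M_0\times\R^d\subset\R^{a+d}$. We define the following smooth functions on $X$, all of which vanish outside $N$.
\begin{itemize}
\item $\zeta_0$ is a cut-off in $|z|$, equal to $1$ for $|z|\leq L/8$ and to $0$ for $|z|\geq L/4$, with $|d\zeta_0|\leq C/L$.
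\item $Z_0=b(|z|)z/|z|$, where $b\geq0$, $|b'|\leq1$, $b(\rho)=\rho$ for $\rho\leq L/4$, and $b(\rho)=0$ for $\rho\geq3L/4$.
\item $U_0=(\zeta_0\pi,Z_0)$, with values in $\R^{a+d}$.
\item $\sigma_0=\zeta_0\eta$ on the first half of $M$, and $\sigma_0=-\zeta_0\eta$ on the second half.
\end{itemize}
Let $\zeta,Z,U,\sigma$ be their heat extensions. Since $\pi$ does not increase distances, for every unit vector $e\in\R^{a+d}$ we have
\begin{equation}\label{lip}
|d\langle e,U\rangle|\leq1+o(1)\quad\text{on }X\times[0,T].
\end{equation}
The part of space-time which comes from the middle of the neck is
$$O=\{(x,t)\in X\times[0,T]\ :\ \zeta>1/2,\ |Z|<1\}.$$
At time $0$ it is $M\times B^d(1)$. Put $N'=M\times B^d(L/8)$. On $N'$ we have $U_0=(\pi,z)\in S$.

\begin{lem}\label{local}
For large $j$ the map $Z:O\to B^d(1)$ is proper, and $O$ has no points with $t=T$. At each $(x,t)\in O$ with $t>0$,
\begin{gather}
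\nu(X-N')\leq C/L^2,\label{tail}\\
t\int_X|df|^2d\nu+t\int_Ns\,d\nu\leq\frac m2+o(1),\label{energy}\\
t\int_X|d\sigma_0|^2d\nu+t\,\nu(N\cap\{\eta<1\})\leq C/j.\label{invisible}
\end{gather}
\end{lem}
\begin{proof}
Suppose that $\zeta(x,t)\geq1/2$ and $|Z(x,t)|\leq1$. By Theorem \ref{heat}(i), $\Var_\nu(\zeta_0)\leq C/L^2$ and $\Var_\nu(Z_0)\leq C$. By Chebyshev's inequality, $\{\zeta_0=0\}$ and $\{|Z_0|\geq L/8\}$ both have $\nu$-measure at most $C/L^2$. Their union contains $X-N'$, which proves (\ref{tail}).

It follows that $\zeta(x,t)\geq1-C/L^2>1/2$. The set $\{\zeta\geq1/2\}$ is compact, because $\zeta_0$ has compact support and the curvature is bounded. Hence $Z$ is proper on $O$.

By (\ref{start}) and (\ref{tail}), $t\int_{X-N}s\,d\nu\geq-C/(t_jL^2)=o(1)$. So (\ref{energy}) follows from Theorem \ref{heat}(ii). As $s\geq1/2$ on $N$, it implies $t\leq m+o(1)<T$. Finally (\ref{invisible}) follows from (\ref{energy}), Proposition \ref{neck}(iii) and $|d\zeta_0|\leq C/L$.
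\end{proof}

Inequality (\ref{invisible}) says that the heat kernels do not see the gluing region. It also forces each of them to choose one half of $M$. Put $\tau=j^{-1/2}$.

At a point of $O$ we have $\Var_\nu(U_0)\leq Ct$, and $U_0\in S$ on a set of $\nu$-measure at least $1/2$. So $U(x,t)$ is within $C\sqrt t$ of $S$. For large $j$ we can therefore compose $U$ with the nearest point projection onto $S$. This gives a smooth proper map
$$\Psi:O\cap\{t\leq\tau\}\longrightarrow M_0\times B^d(1),$$
whose second component is $Z$. Fix a closed ball $D\subset M_0-W$.

\begin{lem}\label{side}
Let $(x,t)\in O$. If $t\geq\tau$, or if $t\leq\tau$ and $\Psi(x,t)\in D\times B^d(1)$, then $\sigma(x,t)^2=1-o(1)$.
\end{lem}
\begin{proof}
The case $t=0$ is clear. For $t>0$, (\ref{invisible}) and Theorem \ref{heat}(i) give $\Var_\nu(\sigma_0)\leq C/j$. Since $\sigma^2=\int\sigma_0^2\,d\nu-\Var_\nu(\sigma_0)$, and $\sigma_0^2=1$ on $N'\cap\{\eta=1\}$, it suffices by (\ref{tail}) to show that $\nu(N'\cap\{\eta<1\})=o(1)$.

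If $t\geq\tau$, this measure is at most $C/(j\tau)$ by (\ref{invisible}). In the other case, the values of $U_0$ on $N'\cap\{\eta<1\}$ lie within $j^{-2}$ of $W\times\R^d$. They are thus at a definite distance from $U(x,t)$, and Chebyshev's inequality bounds the measure by $C\tau$.
\end{proof}

The next lemma is the main step. It obtains regularity from the equality case of a sharp Euclidean inequality, as in Perelman's proof of pseudolocality and, for Poincar\'e--Einstein metrics, in \cite{LQS,MWYZ}. The use of solutions of the heat equation as coordinates follows Bamler \cite{bam3}.

\begin{lem}\label{diffeo}
For large $j$, the map $\Psi(\cdot,\tau)$ is a local diffeomorphism on $O\cap\{t=\tau\}$.
\end{lem}
\begin{proof}
Take any sequence of points $(x,\tau)\in O$, one for each $j$. Put $p=\Psi(x,\tau)$, and take any unit vectors $e\in T_pS$. At $U(x,\tau)$, the differential of the nearest point projection differs from the orthogonal projection onto $T_pS$ by $O(\sqrt\tau)$. In view of (\ref{lip}), it is enough to show that, along a subsequence,
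\begin{equation}\label{goal}
|d\langle e,U\rangle|(x,\tau)\to1 .
\end{equation}
Indeed, $d\Psi$ is then onto for large $j$, and its source and target both have dimension $m$.

Multiply time and the metrics of $X$, $S$ and $\R^{a+d}$ by $1/\tau$, so that the point becomes $(x,1)$. This does not affect $\nu$, $f$ or (\ref{lip}). By Lemma \ref{side} and its proof we may assume that $\sigma(x,1)\to1$ and $\nu(\{\sigma_0=1\})\to1$; the other sign is treated in the same way.

We first show that $\nu$ converges to a Gaussian. Let
$$w_j=\max(\sigma_0,0)\,(4\pi)^{-m/4}e^{-f/2}.$$
By means of $\pi\times\mathrm{id}$ we regard $w_j$ as a compactly supported function on $S$. On its support the two metrics agree up to a factor $1+o(1)$, by Proposition \ref{neck}(ii) and (\ref{start}). Hence (\ref{energy}) and (\ref{invisible}) give
$$\int_Sw_j^2=1+o(1),\qquad4\int_S|dw_j|^2\leq\frac m2+o(1).$$
Now $\Var_\nu(U_0)\leq C$ and $|U(x,1)-p|\leq C$. So the integral of $w_j^2$ outside the ball of radius $A$ about $p$ is at most $C/A^2+o(1)$.

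In normal coordinates $\xi$ at $p$, the rescaled $S$ converges to $\R^m$. By Rellich's theorem, a subsequence of $w_j$ converges in $L^2$ to a function $w\geq0$ on $\R^m$ with
$$\int w^2=1,\qquad 4\int|dw|^2\leq\frac m2 .$$
We choose the coordinates so that $e=\partial/\partial\xi_1$.

Let $e_1=e,e_2,\dots,e_m$ be the coordinate basis of $T_pS$, and put $u_i=\langle e_i,U-U(x,1)\rangle$. The vector $U(x,1)-p$ is normal to $S$. So on $\{\sigma_0=1\}$ the initial value of $u_i$ converges locally uniformly to $\xi_i$. By (\ref{var}) and (\ref{lip}), $\int u_i(\cdot,0)^2d\nu\leq2+o(1)$. Therefore $\int|\xi|^2w^2\leq2m$, and
$$m=-2\int w\,\langle\xi,\nabla w\rangle\leq2\Big(\int|\xi|^2w^2\Big)^{1/2}\Big(\int|dw|^2\Big)^{1/2}\leq m .$$
Equality holds throughout. Thus $\nabla w=-\xi w/4$, and $w^2=(4\pi)^{-m/2}e^{-|\xi|^2/4}$. In particular $\int\xi_1^2w^2=2$, and Fatou's lemma gives
\begin{equation}\label{two}
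\int u_1(\cdot,0)^2\,d\nu\to2 .
\end{equation}

Next we bound the curvature near $(x,1)$. Since $w_j\to w$ in $L^2$, the distribution of $f$ under $\nu$ converges to that of $|\xi|^2/4$ under $w^2d\xi$. By Theorem \ref{heat}(i) and (\ref{energy}), $\Var_\nu(f)\leq C$. These two facts bound $f$ in $L^2(\nu)$, so the means converge:
$$\int f\,d\nu\to\int\frac{|\xi|^2}4\,w^2=\frac m2 .$$
By Theorem \ref{heat}(iii), the curvature is uniformly bounded on a backward parabolic neighborhood of $(x,1)$ of fixed size. By (\ref{lip}) and the local Bernstein--Shi estimate, $|\nabla du_1|\leq C$ on a smaller such neighborhood.

Finally, let $\Lambda_j\to1$ be an upper bound for $|du_1|^2$, and put $Q=\Lambda_j-|du_1|^2\geq0$. By (\ref{var}) and (\ref{two}),
\begin{equation}\label{avg}
\int_0^1\!\!\int Q\,d\nu_{x,1;t'}\,dt'\to0 .
\end{equation}
Let $\omega$ be a nonincreasing cut-off function of the $g_t$-distance from $x$, with $\omega=1$ near $x$ and with support in the smaller neighborhood. By the curvature bound and Laplacian comparison, $|d\omega|\leq C$ and $(\partial_t-\Delta)\omega\leq C$ in the barrier sense. Since $(\partial_t-\Delta)Q=2|\nabla du_1|^2$, we get $(\partial_t-\Delta)(\omega Q)\leq C$ for $t$ in a fixed interval $[1-\delta_0,1]$. The maximum principle gives
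$$Q(x,1)\leq\int Q\,d\nu_{x,1;t'}+C(1-t')\qquad\text{for }t'\in[1-\delta_0,1].$$
Average over $t'\in[1-\delta,1]$ and use (\ref{avg}). We get $\limsup Q(x,1)\leq C\delta$ for every small $\delta>0$, which proves (\ref{goal}).
\end{proof}

We can now finish the proof. Fix a large $j$. By Lemma \ref{side}, the set
$$O^+=O\cap\{t\geq\tau,\ \sigma>0\}$$
is open and closed in $O\cap\{t\geq\tau\}$. By Lemmas \ref{local} and \ref{diffeo},
$$\Psi:O^+\cap\{t=\tau\}\to M_0\times B^d(1)$$
is a proper local diffeomorphism, and hence a finite covering.

Its degree is odd. To see this, take a regular value of $\Psi$ on $O\cap\{0\leq t\leq\tau\}$ lying in $D\times B^d(1)$. It is also regular on the slices $t=0$ and $t=\tau$. Its preimage is a compact $1$-manifold, on which $\sigma$ does not vanish by Lemma \ref{side}. At $t=0$ the preimage consists of two points, with $\sigma=1$ and $\sigma=-1$. So the part where $\sigma>0$ has an odd number of boundary points at $t=\tau$.

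Now let $z_0$ be a regular value of $Z$ on $O^+$, and put $V=O^+\cap Z^{-1}(z_0)$. By Lemma \ref{local}, $V$ is a compact $(k+1)$-manifold which does not reach $t=T$. Its boundary $V\cap\{t=\tau\}$ covers $M_0$ with odd degree, so it has the same Stiefel--Whitney numbers as $M_0$. Hence all these numbers vanish, and $M_0$ is a boundary by Thom's theorem \cite{thom}. This contradiction proves Theorem \ref{main}.\hfill\rule{.5em}{1em}

\section{Examples}
Consider $M_0=\HP^2$ and $W=\HP^1$, so that $q=4$. Since $\chi(\HP^2)=3$, the manifold $M_0$ is not a boundary. The complement of a tubular neighborhood of $W$ is a ball, so $M=S^8$.

\begin{lem}\label{iso}
The metrics $h_j$ on $S^8$ obtained from the Fubini--Study metric are isotopic to the round metric.
\end{lem}
\begin{proof}
Write the unit round metric of $S^7$ as $g_V+g_H$, according to the Hopf fibration over $S^4$. Then
$$h_0=dr^2+\sin^2r\cos^2r\,g_V+\cos^2r\,g_H,\qquad0<r<\pi/2,$$
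and
$$s_{h_0}=128,\qquad H=3\cot r-7\tan r,\qquad s_r=\frac{6\sin^{-2}r+48-12\sin^2r}{\cos^2r}\geq42 .$$
Formula (\ref{scal}) holds on the whole range of $r$. For any $\varepsilon\in(0,\pi/2)$ take $y=\cos^2r/\cos^2\varepsilon$. The metric $h_y$ is smooth at the pole $r=\pi/2$ as well. Since $Hy'=(14\tan^2r-6)y$, we have $s_{h_y}\geq128(1-y)+36y>0$.

For $\varepsilon=\varepsilon_j$ we join $y_j$ to this $y$ linearly. The scalar curvature stays positive, because (\ref{scal}) is affine in $y$. Then we let $\varepsilon\to\pi/2$. Put $\delta=\pi/2-\varepsilon$ and $\rho=(\pi/2-r)/\delta$. The metrics $\delta^{-2}h_y$ converge smoothly to the double of $d\rho^2/(1-\rho^2)+\rho^2g_{S^7}$, which is round.
\end{proof}

To reach all dimensions we view $S^n$, where $n=m-1=\alpha+\beta+1$, as a compactification of $(0,\ell)\times S^\alpha\times S^\beta$, with metrics
\begin{equation}\label{warp}
d\theta^2+a_1(\theta)^2g_{S^\alpha}+a_2(\theta)^2g_{S^\beta}.
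\end{equation}
Here $a_1$ vanishes at $\theta=0$ and $a_2$ vanishes at $\theta=\ell$. We assume $\alpha\geq2$ and $\beta\geq0$. The scalar curvature is
$$-2\alpha\frac{a_1''}{a_1}-2\beta\frac{a_2''}{a_2}+\alpha(\alpha-1)\frac{1-a_1'^2}{a_1^2}+\beta(\beta-1)\frac{1-a_2'^2}{a_2^2}-2\alpha\beta\frac{a_1'a_2'}{a_1a_2}.$$
It is positive if $a_1$ is concave and nondecreasing with $a_1'''(0)<0$, and $a_2$ is concave and nonincreasing. These conditions are convex, and they hold for the round metric of radius $2\ell/\pi$. So all such metrics are isotopic to the round one.

Fix a smooth concave function $\psi$ with $\psi=\sin$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. For $\ell\geq2+2R$, the above applies to the mixed torpedo metric (cf.\ \cite{walsh})
\begin{equation}\label{torp}
a_1=\psi(\theta),\qquad a_2=R\,\psi((\ell-\theta)/R).
\end{equation}

We will use cones over links $\delta^2h$, where $s_h>0$ and $\delta$ is small. They have positive scalar curvature, and the substitution $r=\delta^{-1}+z$ writes their metric as
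\begin{equation}\label{conez}
dz^2+(1+\delta z)^2h .
\end{equation}
A cone is scale invariant. So if a Ricci flow comes out of it, we may assume after a parabolic rescaling that $r_0$ and $T_0$ are as large as we wish.

\medskip\noindent{\bf Proof of Theorem \ref{cone}(ii).}
Let $\gamma_1$ be the metric on $S^8$, and $\epsilon,L,T_*$ the constants, given by Theorem \ref{main} for $d=m-8$. By Lemma \ref{iso} there is a smooth isotopy $\gamma_\lambda$, $0\leq\lambda\leq1$, from the unit round metric $\gamma_0$ to $\gamma_1$. If $m=9$, put $h=\gamma_1$.

If $m>9$, start from (\ref{torp}) with $\alpha=8$ and $\beta=m-10$. For $\theta\geq2$ replace $g_{S^8}$ by $\gamma_{\lambda\chi(\theta)}$, where $\chi$ increases from $0$ to $1$ in the interior of $[2,\ell-2R]$. If this interval is long and $\chi$ varies slowly, the scalar curvature is positive for all $\lambda\in[0,1]$. Let $h$ be the metric for $\lambda=1$. It is isotopic to the round metric. For large $R$ it contains an open set as close as we wish to $(S^8,\gamma_1)\times B^{m-9}(L)$.

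By (\ref{conez}), for small $\delta$ the cone $C(\delta^2h)$ contains a relatively compact open set which is $\epsilon/2$-close to $(S^8,\gamma_1)\times B^{m-8}(L)$. Suppose that a Ricci flow comes out of this cone. Rescale it so that this set lies in the domain of $\phi$ and $T_0>T_*+1$. Started at a sufficiently small positive time, the flow contradicts Theorem \ref{main}.\hfill\rule{.5em}{1em}

\medskip\noindent{\bf Proof of Theorem \ref{cone}(i).}
Take $\alpha=2$ and $\beta=n-3\geq2$ in (\ref{warp}). For $R\geq1$ put
$$a_1(\theta)=R^{\chi(\theta)}\psi(\theta/R),\qquad a_2(\theta)=a_1(\ell-\theta),$$
where $\chi$ is $1$ on $[0,2R]$ and decreases to $0$ before $\ell/2$. At every point one of the two spheres is a product factor of radius $1$, and contributes at least $2$ to the scalar curvature. So if $\ell$ is large and $\chi$ varies slowly, the resulting metric $h$ has $s_h\geq1$. The same holds when $R$ is decreased to $1$ with $\chi$ and $\ell$ fixed. This ends at (\ref{torp}), so $h$ is isotopic to the round metric.

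Let $K=S^3\vee S^{n-2}\subset\R^4\times\R^{n-1}$, and define $F:S^n\to K$ as follows. For $\theta\leq2R$ it sends $(\theta,v_1,v_2)$ to $(\sin(\pi\theta/2R)v_1,\cos(\pi\theta/2R))\in S^3$. For $\theta\geq\ell-2R$ it is the analogous map to $S^{n-2}$. Elsewhere it is the common point of the two spheres. Then $F$ has Lipschitz constant at most $\pi/R$, and it is homotopic to the attaching map of the top cell of $S^3\times S^{n-2}$.

It suffices to show that, for large $R$ and then small $\delta$, any flow out of $C(\delta^2h)$ makes $F$ extend to a map $X_-\to K$. Indeed, we then get a map $X_-\cup D^m\to S^3\times S^{n-2}$ of degree $1$ modulo $2$. It is injective on $\Z_2$-cohomology, so $H^3(X_-;\Z_2)\neq0$.

Put $T=4m$ and $L=1/2\delta$. From now on $C$ depends only on $m$. On $\{z\geq-L-2\}$ the metric (\ref{conez}) has bounded geometry, uniformly for small $\delta$. On $\{|z|\leq L\}$ its scalar curvature is at least $1/3$. It becomes flat on larger and larger scales as $z\to\infty$. Choose $z_1\geq L$ large, let $\Sigma=\{z=z_1\}$, and take $X_-$ to be the domain bounded by $\Sigma$.

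Start the rescaled flow at a very small time, apply Lemma \ref{pseudo}, and restart it. We obtain a flow on $[0,T]$ and a constant $t_0>0$, independent of $\delta$, such that:
\begin{itemize}
\item $g_0$ is within a factor $2$ of (\ref{conez}) on $\{-L\leq z\leq3z_1\}$;
\item at time $0$ we have $s\geq1/4$ on $\{|z|\leq L\}$, and $s\geq-m/2t_0$ on $X$;
\item $|\Rm|\leq1$ on the unit balls centered on $\Sigma$, for $0\leq t\leq T$.
\end{itemize}

Let $u_0$ be $z$ truncated to $[-L,3z_1]$ and extended by constants, and let $u$ be its heat extension. Then $|du|\leq2$ and $\Var_\nu(u_0)\leq C$. If $u(x,T)=0$, then $\{|z|<L\}$ has $\nu$-measure at least $1-C/L^2$, and Theorem \ref{heat}(ii) gives
$$\frac T4\Big(1-\frac C{L^2}\Big)-\frac C{t_0L^2}\leq\frac m2 .$$
This is false for small $\delta$. So $u(\cdot,T)$ has no zeros.

On $\Sigma$ the local Bernstein--Shi estimate gives $|\partial_tu|\leq C/\sqrt t$, and hence $|u-z_1|\leq C$. By the maximum principle on $X_-$ and the connectedness of $X_-$,
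$$0<u\leq z_1+C\quad\text{on}\quad E=(\Sigma\times[0,T])\cup(X_-\times\{T\}).$$
At every point of $E$, the set $\{-L/2\leq z\leq2z_1\}$ therefore has $\nu$-measure at least $1/2$.

Multiply $F$ by a cut-off in $z$ which is $1$ on this set, vanishes outside $\{-L<z<3z_1\}$, and has gradient at most $C/L$. The product is a Lipschitz map on $X$, whose variance is at most $C(R^{-1}+L^{-1})^2$. So on $E$ its heat extension lies within $C(R^{-1}+L^{-1})$ of $K$. For large $R$ and small $\delta$ we can retract it to $K$. We obtain a map $E\to K$ which equals $F$ on $\Sigma\times\{0\}$. Since $E$ is $X_-$ with a collar attached, this is the required extension.\hfill\rule{.5em}{1em}

\medskip
Inserting the cone of Theorem \ref{cone}(ii) near a point, we see that every closed manifold of dimension $m\geq9$ carries a metric, smooth away from one point and uniformly equivalent to a smooth metric, from which no Ricci flow starts. This remains so if the flow is allowed to live on another manifold, provided that it converges to the metric locally smoothly away from the point.

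\begin{rmk}
Links other than spheres give examples in lower dimensions. Taking $M_0=\mathbb CP^2$, $W$ a point and $d=1$ in Theorem \ref{main}, we get a $5$-dimensional cone of positive scalar curvature over $\mathbb CP^2\sharp\overline{\mathbb CP^2}$ out of which no Ricci flow comes. This link is simply connected and bounds an oriented manifold.
\end{rmk}

\end{document}
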